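# Sharp resonance counting for almost every real-analytic Anosov diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jézéquel proved that a real-analytic Anosov diffeomorphism of a $d$-manifold has $O(|\log r|^d)$ Ruelle resonances of modulus at least $r$, and raised the question of whether this is optimal. We prove a matching lower bound, valid for all small $r$, for almost every real-analytic Anosov diffeomorphism of any closed connected manifold. The proof uses a degree function to express a high derivative of the dynamical determinant as a sum of squares.

## 1. Introduction

Let $M$ be a closed connected real-analytic manifold of dimension $d$. Fix a real-analytic weight $w:M\to\mathbb R$ with $w\not\equiv0$; the main case is $w=1$. For a real-analytic Anosov diffeomorphism $F$, the dynamical determinant
$$
\mathcal D_F(z)=\exp\Big(-\sum_{m\ge1}\frac{z^m}{m}\sum_{F^mx=x}\frac{\prod_{i=0}^{m-1}w(F^ix)}{|\det(I-DF^m(x))|}\Big)=\sum_{n\ge0}a_nz^n \tag{1}
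$$
is entire. The inverses $\rho_1,\rho_2,\dots$ of its zeros are the Ruelle resonances of the operator $f\mapsto w\cdot f\circ F$. We list them with multiplicity, by decreasing modulus, and put $N_F(r)=\#\{j:|\rho_j|\ge r\}$.

### Previous results

Jézéquel [J1] proved that $N_F(r)=O(|\log r|^d)$. No matching lower bound holds for all $F$: when $w=1$, a linear toral automorphism has only the resonance $1$. The known lower bounds for $w=1$ come from the two-torus.

- Adam [A] showed that generic perturbations of a linear map of $\mathbb T^2$ have a nontrivial resonance.
- Slipantschuk, Bandtlow and Just [SBJ1, SBJ2] and Pollicott and Sewell [PS] computed the resonances of special rational maps of $\mathbb T^2$. Every homotopy class of Anosov diffeomorphisms of $\mathbb T^2$ contains an example with $N_F(r)\asymp|\log r|^2$ [SBJ2].
- Adapting work of Bandtlow and Naud [BN] on circle maps, Jézéquel [J1] proved a dichotomy. In each connected component of the space of analytic Anosov diffeomorphisms, the equality
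$$
\limsup_{r\to0}\frac{\log N_F(r)}{\log|\log r|}=d \tag{2}
$$
holds either nowhere or on a dense set. He deduced that it holds on a dense set when $M=\mathbb T^2$.

See [J2] for a recent account. Products of the two-dimensional examples decide the dichotomy for some components on even-dimensional tori. To my knowledge it was open in general. Even on $\mathbb T^2$, the density statement gives only $N_F(r)\ge|\log r|^{2-o(1)}$ along a sequence of radii.

### The result

Embed $M$ analytically in some $\mathbb R^{d'}$, and let $\Omega_\tau=\{z\in\mathbb C^{d'}:\operatorname{dist}(z,M)<\tau\}$. The nearest-point projection $\Pi$ onto $M$ extends holomorphically to some $\Omega_{\tau_0}$.

Let $\mathcal B_\tau$ be the real Banach algebra of functions that are continuous on $\overline\Omega_\tau$, holomorphic inside, and real at real points, with the supremum norm. Put $\mathcal X_\tau=\mathcal B_\tau^{d'}$ and
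$$
F_v=\Pi\circ v|_M,\qquad \mathcal O_\tau=\{v\in\mathcal X_\tau:\ v(\overline\Omega_\tau)\subset\Omega_{\tau_0},\ F_v\text{ is an Anosov diffeomorphism}\}.
$$
The set $\mathcal O_\tau$ is open in the separable Banach space $\mathcal X_\tau$. Every analytic Anosov diffeomorphism $F$ equals $F_v$ with $v=F\circ\Pi$, and this $v$ lies in $\mathcal O_\tau$ for all small $\tau$.

"Almost every" is meant in the sense of prevalence [HSY]. A set is *shy* if it lies in a Borel set all of whose translates are null for some compactly supported probability measure. A property holds almost everywhere if it fails only on a shy set. Shy sets have empty interior, and countable unions of shy sets are shy.

**Theorem 1.** *For all sufficiently small $\tau$ and almost every $v\in\mathcal O_\tau$, there are $c,C,r_0>0$ such that*
$$
c\,|\log r|^d\le N_{F_v}(r)\le C\,|\log r|^d\qquad\text{for all }0<r<r_0. \tag{3}
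$$
*In particular, every real-analytic Anosov diffeomorphism of $M$ is a limit, uniformly on a complex neighbourhood of $M$, of Anosov diffeomorphisms satisfying (3).*

The lower bound is the new part. It shows that the "nowhere" alternative in Jézéquel's dichotomy never occurs, on any manifold and without assuming transitivity. It also replaces (2) by a bound of the exact order at every scale, and density by prevalence. These two improvements are new even on $\mathbb T^2$.

The suspension with roof $1$ of a map satisfying (3) has resonances $\log\rho_j+2\pi i\mathbb Z$. So the bound $O(R^{\dim})$ on the number of resonances of an analytic Anosov flow in a disc of radius $R$ (see [J3]) is attained in every dimension at least $3$.

We make no claim about perturbations constrained to preserve volume.

### Method

Pollicott and Sewell [PS] introduce a *degree function* on monomials that their operators never lower. Only the degree-preserving blocks then matter, and these are explicit and multiply under composition.

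A general Anosov map has no such grading of Fourier modes, but one step of our proof resembles their argument. We grade monomials in the *parameters of a perturbation*. For suitable perturbations, the degree-zero block of an $n$-th derivative of $a_n$ is a sum of squared Vandermonde determinants over invariant sets of $n$ points (§3).

One large term then suffices. We construct it from random periodic orbits in a horseshoe (§§4–5). A Remez inequality converts the large derivative into a lower bound on $|a_n|$ for almost every map (§6).

## 2. Tools and conventions

We use standard hyperbolic theory [KH] and four published results.

**(T1)** [J1] $\log|\mathcal D_F(z)|\le C+C(\log(1+|z|))^{d+1}$, and $N_F(r)=O(|\log r|^d)$. Consequently $\sum_j|\rho_j|^{1/2}<\infty$ and, by Hadamard's theorem, $\mathcal D_F(z)=\prod_j(1-\rho_jz)$.

**(T2)** (Siegel's theorem; see [P].) Let a holomorphic germ fix $0\in\mathbb C^d$, with diagonalizable derivative having nonzero eigenvalues $\mu_1,\dots,\mu_d$. If $|\mu^\alpha-\mu_j|\ge c|\alpha|^{-C}$ for all $j$ and all $\alpha\in\mathbb N_0^d$ with $|\alpha|\ge2$, then the germ is holomorphically linearizable. The linearization tangent to the identity is unique, so it is real if the germ is real.

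**(T3)** (Hörmander–Bombieri [B].) If $\varphi\not\equiv-\infty$ is plurisubharmonic on $\mathbb C^d$, there is an entire function $Q\not\equiv0$ with $\int|Q|^2e^{-\varphi}(1+|z|^2)^{-3d}<\infty$.

**(T4)** (Brudnyi–Ganzburg [BG].) Let $V\subset\mathbb R^r$ be a convex body, $E\subset V$ a set of positive measure, and $p$ a real polynomial of degree at most $k$. Then $\sup_V|p|\le(4r|V|/|E|)^k\sup_E|p|$.

By separability, a set is shy if each of its points has a neighbourhood in which it is shy. In particular, *the zero set of a nonzero analytic function $f$ on a ball is shy*. Indeed, near each point some directional derivative $\partial_h^kf$ does not vanish, so lines parallel to $h$ meet the zero set there in discrete sets.

Order the coordinates so that $z_1,\dots,z_d$ form a chart of $M$ at some point $x_*$. Then $\partial_1\Pi_1(x_*)>0$. We take $\tau_0$ so small that $\partial_1\Pi_1>0$ on the real fibre of $\Pi$ over $x_*$.

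Fix $\tau$ with $w\circ\Pi\in\mathcal B_\tau$, and drop the index $\tau$. For $v\in\mathcal O$ put
$$
\chi_v=(\partial_1\Pi_1)\circ v,\qquad g_v=(w\circ\Pi)\,\chi_v .
$$
These lie in $\mathcal B$ and depend continuously on $v$. Since $F_v$ is onto, $\chi_v\not\equiv0$ on $M$. Since $M$ is connected, $g_v\not\equiv0$ on $M$.

We write $a_n(v)$ for the coefficients (1) of $F_v$. They are analytic in $v$, because periodic points are nondegenerate.

## 3. A sum of squares

Fix $v\in\mathcal O$ and write $F,\chi,g$ for $F_v,\chi_v,g_v$. For $h\in\mathcal B$, let $\partial_h$ denote differentiation in the direction $he_1\in\mathcal X$. Put $u(z)=z_1$ and $\beta=u-u\circ F$.

For a finite invariant set $S$, let
$$
\mathcal J(S)=\prod_{\gamma\subset S}|\det(I-DF^{|\gamma|}(x_\gamma))|,
$$
where $\gamma$ runs over the orbits in $S$ and $x_\gamma\in\gamma$.

**Proposition 2.** *Let $\phi_1,\dots,\phi_n$ be real polynomials on $\mathbb R^{d'}$. Put*
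$$
\Delta(x_1,\dots,x_n)=\det\big(\phi_j(x_i)\big),\qquad h_{jk}=e^{s\beta}\,g\,\phi_j\cdot(\phi_k\circ F).
$$
*Writing $[s^n]$ for the coefficient of $s^n$, we have*
$$
[s^n]\sum_{\pi\in\mathfrak S_n}\operatorname{sgn}(\pi)\,\partial_{h_{1\pi(1)}}\cdots\partial_{h_{n\pi(n)}}a_n(v)
=(-1)^n\sum_{\substack{F(S)=S\\|S|=n}}\frac{\Delta(S)^2}{\mathcal J(S)}\prod_{x\in S}g(x)^2 . \tag{4}
$$

*Proof.* **Step 1: expansion of $a_n$.** Put $W(x)=\prod_iw(x_i)$. Expanding (1) by the cycle decomposition of permutations gives
$$
a_n=\frac{(-1)^n}{n!}\sum_{\sigma\in\mathfrak S_n}\operatorname{sgn}(\sigma)\sum_{\substack{x\in M^n\\Fx_i=x_{\sigma(i)}\ \forall i}}\frac{W(x)}{\mathcal J_\sigma(x)} . \tag{5}
$$
Here $\mathcal J_\sigma(x)$ is the product, over the cycles $c$ of $\sigma$, of $|\det(I-DF^{|c|}(x_i))|$ with $i\in c$. It is also the absolute Jacobian of the system $Fx_i-x_{\sigma(i)}=0$, where the $i$-th equation is written in the chart used for $x_{\sigma(i)}$.

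**Step 2: differentiating one term.** Fix a pair $(\sigma,x^0)$ occurring in (5). Put $\Phi(y,t)=\Pi(v(y)+te_1)$ and, in charts,
$$
E_i(x,t)=\Phi(x_i,t_i)-x_{\sigma(i)},\qquad t\in\mathbb R^n .
$$
For small $t$, let $x(t)$ be the solution of $E(x,t)=0$ near $x^0$, and let $\mathcal J(t)=|\det\partial_xE(x(t),t)|$.

Let $I(h)$ be the term $W/\mathcal J_\sigma$ of $a_n(v+he_1)$ that continues $(\sigma,x^0)$. We claim the following form of the Lagrange–Good inversion formula:
$$
\partial_{h_1}\cdots\partial_{h_n}I(0)=\sum_{i_1,\dots,i_n=1}^n\partial_{t_{i_1}}\cdots\partial_{t_{i_n}}\Big|_{t=0}\frac{W(x(t))\prod_jh_j(x_{i_j}(t))}{\mathcal J(t)} . \tag{6}
$$

Let $\delta_\epsilon$ be a smooth compactly supported approximate identity on $\mathbb R^{nd}$. Let $\vartheta$ be a cutoff with small support, equal to $1$ near $x^0$. For smooth $\Theta$, as $\epsilon\to0$,
$$
\int\delta_\epsilon\big(E(x,h(x_1),\dots,h(x_n))\big)W\vartheta\,dx\to I(h),\qquad
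\int\delta_\epsilon(E(x,t))\,\Theta\vartheta\,dx\to\frac{\Theta(x(t))}{\mathcal J(t)} .
$$
Take the argument of $\delta_\epsilon$ as the variable of integration. This shows that both limits hold with all derivatives in $t$ and in $h\in\operatorname{span}(h_1,\dots,h_n)$. For fixed $\epsilon$, the analogue of (6) is the chain rule under the integral sign. Letting $\epsilon\to0$ proves (6).

**Step 3: antisymmetrization.** Take $h_j=h_{j\pi(j)}$ in (6) and sum against $\operatorname{sgn}(\pi)$. The product $\prod_jh_j(x_{i_j})$ becomes
$$
\det\big(\phi_k(Fx_{i_j})\big)_{j,k}\ \prod_j(e^{s\beta}g\phi_j)(x_{i_j}).
$$
This vanishes identically in $x$ if two of the indices $i_j$ coincide. The remaining terms add up to
$$
\partial_{t_1}\cdots\partial_{t_n}\Big|_{t=0}\Big(e^{s\sum_i\beta(x_i(t))}\,Z(t)\Big),\qquad
Z(t)=\frac{\Delta(x)\,\Delta(Fx)\prod_i(wg)(x_i)}{\mathcal J(t)}\bigg|_{x=x(t)} . \tag{7}
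$$

**Step 4: the degree function.** Define
$$
\deg(s^kt^\alpha)=|\alpha|-k .
$$
If a formal series has no monomial of negative degree, multiplication by it never lowers the degree. As in [PS, §4.2], the degree-zero part of a product of such series is the product of their degree-zero parts.

Both factors in (7) are of this kind. For $Z$ this is clear, and the degree-zero part is $Z(0)$. For the exponential, the equation $E(x(t),t)=0$ gives
$$
\begin{aligned}
\sum_i\beta(x_i(t))&=\sum_i\big[u(x_{\sigma(i)}(t))-u(Fx_i(t))\big]\\
&=\sum_i\big[u(\Phi(x_i(t),t_i))-u(\Phi(x_i(t),0))\big]=\sum_i\chi(x_i^0)\,t_i+O(|t|^2).
\end{aligned}
$$
So the exponential has no monomial of negative degree, and its degree-zero part is $\exp\big(s\sum_i\chi(x_i^0)t_i\big)$.

The monomial $s^nt_1\cdots t_n$ has degree zero. Hence the coefficient of $s^n$ in (7) is
$$
Z(0)\prod_i\chi(x_i^0)=\operatorname{sgn}(\sigma)\,\frac{\Delta(x^0)^2\prod_ig(x_i^0)^2}{\mathcal J_\sigma(x^0)},
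$$
where we used $\Delta(Fx^0)=\operatorname{sgn}(\sigma)\Delta(x^0)$. This sign cancels the one in (5).

Only tuples of distinct points contribute. Each invariant set of $n$ points arises from exactly $n!$ pairs $(\sigma,x^0)$, which gives (4). ∎

## 4. Periodic orbits on which a polynomial is not small

Let $\mathcal P_K$ be the space of real polynomials of degree at most $K$ in $z_1,\dots,z_d$. We norm it by the sum of the absolute values of the coefficients.

Call an open set $\mathcal V\subset\mathcal O$ *good* if there are $C,K_0$ with the following property. For all $v\in\mathcal V$, $K\ge K_0$ and $P\in\mathcal P_K$ of norm $1$, the map $F_v$ has a periodic orbit $\gamma$ with
$$
|\gamma|\le C\log K,\qquad\prod_{x\in\gamma}|g_v(x)P(x)|\ge e^{-CK|\gamma|}. \tag{8}
$$

**Proposition 3.** *Almost every $v\in\mathcal O$ has a good neighbourhood.*

### 4.1 An inequality for points in general position

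Let $d_u,d_s\ge1$ be the unstable and stable dimensions. Give $\mathbb C^d=\mathbb C^{d_u}\times\mathbb C^{d_s}$ the maximum of the two Euclidean norms. Write $\mathbb B(z,r)$ for its open balls, $\mathbb B_r=\mathbb B(0,r)$, and $|f|_r=\sup_{\mathbb B_r}|f|$.

For an integer $L\ge1$, put
$$
k_0=8Ld+3d,\qquad q_0=\binom{k_0+d}{d},\qquad q=16Lq_0 .
$$
Real points $(\xi_a,\eta_a)$, $1\le a\le q$, are in *$L$-general position* if no nonzero polynomial of degree at most $k_0$ vanishes at $\xi_a$ for $q_0$ indices $a$, and likewise for the $\eta_a$.

This condition is invariant under $GL(d_u)\times GL(d_s)$. It has the form $R\ne0$ for a nonzero real polynomial $R$ in the points. Namely, take the product, over all the relevant evaluation matrices, of the sum of the squares of the maximal minors.

**Lemma 4.** *Let $(\xi_a,\eta_a)\in\mathbb B_1$ be in $L$-general position. There is $\epsilon>0$ with the following property. If $T\ge1/\epsilon$, $|z_{ab}-(\xi_a,\eta_b)|\le\epsilon$ for all $a,b$, and $f\not\equiv0$ is bounded and holomorphic on $\mathbb B_T$, then*
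$$
\frac1{q^2}\sum_{a,b}\log\frac{|f|_1}{\sup_{\mathbb B(z_{ab},T^{-L})}|f|}\le\frac12\log\frac{|f|_T}{|f|_1}. \tag{9}
$$

*Proof.* Suppose (9) fails for $f_k$, with $T_k\to\infty$ and $z^k_{ab}\to(\xi_a,\eta_b)$. The $f_k$ are nonconstant. Put
$$
U_k=\log T_k\cdot\frac{\log(|f_k|/|f_k|_1)}{\log(|f_k|_{T_k}/|f_k|_1)} .
$$
By the three-circles theorem, $U_k\le\log^+|z|$ on $\mathbb B_{T_k}$. Also $\sup_{\mathbb B_1}U_k=0$. So a subsequence converges, in $L^1_{\rm loc}$ and almost everywhere, to a plurisubharmonic function $U\not\equiv-\infty$ on $\mathbb C^d$ with $U\le\log^+|z|$.

Consider the Lelong numbers
$$
\nu(z)=\lim_{r\to0}\frac{\sup_{\mathbb B(z,r)}U}{\log r}.
$$
The numerator is convex in $\log r$. Hence $\nu\le1$, and $U(y)\le\nu(z)\log|y-z|+O(1)$ near $z$.

Apply (T3) with $\varphi=16Ld\,U$. The growth bound on $U$ and the mean value inequality show that $Q$ is a polynomial of degree at most $k_0$. If $\nu(z)\ge1/(8L)$, then $e^{-\varphi(y)}\ge c|y-z|^{-2d}$ near $z$, which forces $Q(z)=0$.

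By general position, $Q(\xi_a,\cdot)\equiv0$ for fewer than $q_0$ indices $a$. For every other $a$, we have $Q(\xi_a,\eta_b)=0$ for fewer than $q_0$ indices $b$. Therefore
$$
\frac1{q^2}\sum_{a,b}\nu(\xi_a,\eta_b)\le\frac1{8L}+\frac{2q_0}q=\frac1{4L}. \tag{10}
$$

Fix $a,b$ and put $s_k(r)=\sup_{\mathbb B(z_{ab}^k,r)}U_k$. This is convex in $\log r$, and $s_k(1)\le1$ for large $k$. So for fixed $r<1$ and large $k$,
$$
\frac{-s_k(T_k^{-L})}{L\log T_k}\le\frac{1-s_k(r)}{\log(1/r)} .
$$
Almost everywhere convergence gives $\liminf_ks_k(r)\ge\sup_{\mathbb B((\xi_a,\eta_b),r/2)}U$. Letting $k\to\infty$ and then $r\to0$, we get
$$
\limsup_k\frac{-s_k(T_k^{-L})}{\log T_k}\le L\,\nu(\xi_a,\eta_b).
$$
The failure of (9) says that the average over $a,b$ of the quotient on the left exceeds $1/2$. This contradicts (10). ∎

### 4.2 Generic homoclinic orbits

**Lemma 5.** *For almost every $v\in\mathcal O$, some iterate $G=F_v^{N_0}$ has a fixed point $p$ and an analytic chart centred at $p$ with the following properties.*

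1. *In the chart, $G(x,y)=(A_u^{-1}x,A_sy)$ is linear. There are $\lambda<1$, $\Lambda$ and an integer $L$ with*
$$\|A_u\|,\|A_s\|\le\lambda,\qquad\|A_u^{-1}\|,\|A_s^{-1}\|\le\Lambda,\qquad\Lambda^2<\lambda^{-L}.$$
2. *There are points $(\xi_a,\eta_a)\in\mathbb B_1$ in $L$-general position and an integer $m\ge1$ with $G^m(\xi_a,0)=(0,\eta_a)$ for all $a$.*

*The chart can be taken holomorphic on $\mathbb B_2$, with arbitrarily small image.*

*Proof.* **Linearization.** Every Anosov diffeomorphism has an infinite basic set, for example an attractor. It therefore has a periodic point $p$, of minimal period $N_0$, with infinitely many homoclinic orbits. We work in a small ball of $\mathcal O$ on which these orbits continue.

The characteristic polynomial of $DG(p)$ is analytic in $v$. Consider polynomial perturbations that vanish on the orbit of $p$ and whose derivative vanishes at the other points of that orbit. These move $DG(p)$ affinely through an open set of matrices. So the map from $v$ to the characteristic polynomial has a nonzero Jacobian, along $d$ fixed directions, at some point. The Jacobian is then nonzero off a shy set. It follows that preimages of null sets are shy.

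Almost every real monic polynomial has simple nonzero roots satisfying the condition in (T2). Indeed, the log-moduli of the real roots and of the conjugate pairs are part of a local coordinate system. For $|\alpha|\ge2$, the quantity $\log|\mu^\alpha/\mu_j|$ is a nonzero integer combination of them, so the Borel–Cantelli lemma applies.

Thus (T2) applies for almost every $v$. Putting $DG(p)$ in real normal form gives property 1, with $\lambda$ and $\Lambda$ determined by the eigenvalues.

**An analytic function detecting general position.** Fix such a $v$, and fix $L$. The same $L$ works for nearby maps. Choose homoclinic points $p_1,\dots,p_q$ of $p$ on distinct $F_v$-orbits.

Let $F'$ be $C^L$-close to $F_v$. Denote the continuations by $G',p',p'_a$, and put $A=DG'(p')$. The eigenvalues of $A$ satisfy no relation $\mu^\alpha=\mu_j$ with $2\le|\alpha|<L$. So, in a fixed chart, there is a unique polynomial map $\ell$ of degree less than $L$ with
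$$
\ell(p')=0,\qquad D\ell(p')=I,\qquad \ell\circ G'=A\ell+O(|z-p'|^L).
$$
Define
$$
\xi_a=\lim_{j\to\infty}A^{j}\ell(G'^{-j}p'_a),\qquad\eta_a=\lim_{j\to\infty}A^{-j}\ell(G'^{j}p'_a).
$$
Since $\Lambda\lambda^L<1$, successive differences decay geometrically, uniformly for $F'$ near $F_v$. The limits lie in the unstable and stable subspaces of $A$, which we identify with $\mathbb R^{d_u}$ and $\mathbb R^{d_s}$ by projection. When $G'$ is linearizable, they are the linearizing coordinates of $p'_a$ on $W^u(p')$ and $W^s(p')$.

Put $\mathcal R(F')=R\big((\xi_a,\eta_a)_a\big)$. This is continuous in the $C^L$ topology. It is also analytic along analytic families of analytic maps. Indeed, $p'$, $\ell$ and the homoclinic orbits extend holomorphically in the parameter by the implicit function theorem in the space of bounded sequences, and the limits remain uniform.

**The function is not identically zero.** Suppose $\mathcal R(F_{v'})=0$ for all $v'$ near $v$. Let $h$ be a polynomial map that is $C^L$-small on $M$. Then $t\mapsto\mathcal R(\Pi\circ(v+th)|_M)$ is analytic on $[0,1]$ and vanishes near $0$, so it vanishes at $1$. Polynomials are dense in $C^L(M)$ and $\Pi$ is a bundle projection. Hence $\mathcal R$ vanishes at every smooth map close to $F_v$.

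Now choose disjoint small balls about the $p_a$ that avoid the orbit of $p$ and all other points of the $q$ homoclinic orbits. Take any $p_a^u\in W^u(p)$ and $p_a^s\in W^s(p)$ close to $p_a$ along these manifolds. There is a smooth diffeomorphism $\theta$, close to the identity and supported in the balls, with $\theta(p_a^u)=p_a^s$.

The map $F'=F_v\circ\theta$ agrees with $F_v$ near the orbit of $p$. Its $a$-th homoclinic orbit has the past of $p_a^u$ and the future of $p_a^s$. So the resulting tuples $(\xi_a,\eta_a)_a$ fill an open set, and $R$ cannot vanish on all of them. This is a contradiction.

Hence almost every $v'$ near $v$ has property 1 and satisfies $\mathcal R(F_{v'})\ne0$. For such $v'$, rescale the linearizing chart. Then replace $(\xi_a,\eta_a)$ by $(A_u^j\xi_a,A_s^j\eta_a)$ with $j$ large. This gives property 2 with $m=2j$. ∎

### 4.3 Proof of Proposition 3

Let $v_0$ be as in Lemma 5, and let $\epsilon$ be given by Lemma 4.

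**Step 1: a horseshoe.** We describe it in cross form, that is, in Rugh's pinning coordinates [R]. The homoclinic intersections are transverse. So near $(\xi_a,0)$ the relation $G^m(x,y)=(x',y')$ can be solved as
$$
(x,y')=H^0_a(x',y),
$$
where $H^0_a$ is holomorphic near $0$ and $H_a^0(0)=(\xi_a,\eta_a)$. For large $k$ put
$$
T=\lambda^{-k},\qquad N_1=(2k+m)N_0,\qquad\kappa(x,y)=(A_u^kx,A_s^ky),
$$
$$
H_a(x,y)=(X_a,Y_a)(x,y)=H_a^0(A_u^{2k}x,A_s^{2k}y).
$$
Along these branches,
$$
\kappa^{-1}F^{N_1}\kappa=\operatorname{diag}(A_u^{-2k},I)\circ G^m\circ\operatorname{diag}(I,A_s^{2k}).
$$
Its derivative and the inverse of that derivative are $O(\Lambda^{2k})=o(T^L)$.

Fix $k$ so large that $T\ge\max(24,1/\epsilon)$ and the following hold for $(x,y)\in\overline{\mathbb B}_T$.

- **(H1)** $F^{N_1}\kappa(X_a(x,y),y)=\kappa(x,Y_a(x,y))$. The points $\Gamma_{a,i}(x,y)=F^i\kappa(X_a(x,y),y)$, for $0\le i\le N_1$, lie in $\Omega_\tau$.
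- **(H2)** $H_a(x,y)\in\mathbb B_1\cap\mathbb B((\xi_a,\eta_a),\epsilon)$, and $\|DH_a\|<1/2$.
- **(H3)** The derivative of $\kappa^{-1}F^{N_1}\kappa$ at $(X_a(x,y),y)$ and its inverse have norm less than $T^L$.

Keep $\kappa$ fixed. By the implicit function theorem and compactness, holomorphic maps $H_a$ with these properties exist for all $v$ near $v_0$. They are real at real points and depend continuously on $v$. All constants below are uniform for such $v$.

**Step 2: nested charts.** Given symbols $a_{-j},\dots,a_j$, consider the system
$$
(x_i,y_{i+1})=H_{a_i}(x_{i+1},y_i),\qquad|i|\le j, \tag{11}
$$
with prescribed boundary data $\zeta=(x_{j+1},y_{-j})\in\mathbb B_T$. By (H2) and the contraction principle, it has a unique solution with all unknowns in $\mathbb B_1$. The solution is holomorphic and $1$-Lipschitz in $\zeta$. By (H1), $F^{N_1}\kappa(x_i,y_i)=\kappa(x_{i+1},y_{i+1})$.

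For $j\ge1$ define $\psi_j(\zeta)=(x_j,y_{1-j})$. This is the boundary data of the system of level $j-1$. By (H2),
$$
\psi_j(\mathbb B_T)\subset\mathbb B_1,\qquad|\psi_j(0)-(\xi_{a_j},\eta_{a_{-j}})|<\epsilon. \tag{12}
$$

Consider an infinitesimal variation $\dot\zeta$. By the Lipschitz bound at level $j-1$, the induced variations of $(x_j,y_j)$ and $(x_{1-j},y_{1-j})$ have norm at most $|D\psi_j\dot\zeta|$. Applying (H3) forwards at the first point and backwards at the second gives $|\dot\zeta|\le T^L|D\psi_j\dot\zeta|$. Lifting straight segments issuing from $\psi_j(0)$, we obtain
$$
\psi_j(\mathbb B_1)\supset\mathbb B(\psi_j(0),T^{-L}). \tag{13}
$$

**Step 3: random symbols.** Let $P\in\mathcal P_K$ have norm $1$, and fix $0\le i<N_1$. Choose the symbols independently and uniformly, and put
$$
f_0=(g_vP)\circ\Gamma_{a_0,i},\qquad f_j=f_{j-1}\circ\psi_j .
$$
We first claim that
$$
e^{-CK}\le|f_0|_1\le|f_0|_T\le e^{CK}. \tag{14}
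$$

The upper bound follows from (H1). For the lower bound, note that $\Gamma_{a,i}$ is a local diffeomorphism from the real unit ball into $M$. Both $g_{v_0}$ and $dz_1\wedge\dots\wedge dz_d$ are nonzero on an open dense subset of $M$. So there is a small real ball on which $|g_v\circ\Gamma_{a,i}|\ge c$, and whose image under $(z_1,\dots,z_d)\circ\Gamma_{a,i}$ contains a fixed cube, for all $v$ near $v_0$. On a fixed cube, $\sup|P|\ge e^{-CK}$. This proves (14).

Define the nonnegative random variables
$$
\delta_j=\log\frac{|f_j|_T}{|f_j|_1},\qquad\ell_j=\log\frac{|f_{j-1}|_1}{|f_j|_1}.
$$
The first is a doubling index, as in the study of nodal sets by Donnelly and Fefferman. By (12), $\delta_j\le\ell_j$.

Condition on $a_{1-j},\dots,a_{j-1}$, which determine $f_{j-1}$. By (12), (13) and Lemma 4, the average of $\ell_j$ over $(a_j,a_{-j})$ is at most $\delta_{j-1}/2$. Hence, by (14),
$$
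\mathbb E\,\delta_j\le\mathbb E\,\ell_j\le2^{-j}CK. \tag{15}
$$

Suppose $\delta_J\le1$. By the Schwarz lemma, the oscillation of $f_J$ on $\mathbb B_1$ is at most $4e|f_J|_1/T\le|f_J|_1/2$. Therefore
$$
\delta_J\le1\quad\Longrightarrow\quad\inf_{\mathbb B_1}\log|f_J|\ge-CK-\sum_{j=1}^J\ell_j. \tag{16}
$$

**Step 4: closing the orbit.** Let $J=\lceil2\log_2K\rceil$. Take a uniformly random word of length $2J+1$ and extend it periodically. The cyclic version of (11) has a unique real solution. It gives a point of $M$ fixed by $F^{N_2}$, where $N_2=(2J+1)N_1$.

Each of the $N_2$ iterates of this point has the form $\Gamma_{a_j,i}(x_{j+1},y_j)$. The value of $g_vP$ there is a value on $\mathbb B_1$ of the function $f_J$ built from $i$ and $a_{j-J},\dots,a_{j+J}$. These $2J+1$ symbols are independent and uniform.

By (15), the probability that $\delta_J>1$ for some iterate is at most $N_22^{-J}CK$, which tends to $0$. By (15) and Markov's inequality, with probability at least $1/2$ the sum of all the $\ell_j$ over all iterates is at most $2CKN_2$.

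For large $K$, some word therefore satisfies both requirements. By (16), the average of $\log|g_vP|$ along its orbit is at least $-C'K$. This is (8). ∎

## 5. A large derivative at every point

Put $n_K=\dim\mathcal P_K=\binom{K+d}d$, so that $n_K\asymp K^d$.

**Proposition 6.** *Let $\mathcal V$ be a sufficiently small good ball. There are $C,K_0$ such that, for all $v\in\mathcal V$ and $K\ge K_0$, there are $n\in[n_K,2n_K]$ and unit vectors $h_1,\dots,h_n\in\mathcal X$ with*
$$
|D^na_n(v)[h_1,\dots,h_n]|\ge e^{-CKn}. \tag{17}
$$

*Proof.* We build an invariant set $S$, together with one polynomial for each of its points, so that the evaluation matrix is triangular. Start with $S=\emptyset$.

While $|S|<n_K$, choose $P\in\mathcal P_K$ of norm $1$ vanishing on $S$. Let $\gamma=\{x_1,\dots,x_l\}$ be an orbit satisfying (8). It is disjoint from $S$, because $P$ has no zero on it. Append $x_1,\dots,x_l$ to $S$, and attach to $x_i$ the polynomial
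$$
\phi(z)=P(z)\prod_{j<i}\Big\langle z-x_j,\ \frac{x_i-x_j}{|x_i-x_j|}\Big\rangle .
$$
This polynomial vanishes at all earlier points of $S$.

By expansivity and the Lipschitz bound on $F_v$, distinct points of $\gamma$ are at least $e^{-Cl}$ apart. Since $l\le C\log K$,
$$
|\phi(x_i)|\ge e^{-Cl^2}|P(x_i)|\ge e^{-CK}|P(x_i)|.
$$

For large $K$, the process stops with $n=|S|\in[n_K,2n_K]$. Triangularity and (8) give
$$
|\Delta(S)|\prod_{x\in S}|g_v(x)|\ge e^{-CKn}.
$$
Also $\mathcal J(S)\le C^n$. All terms on the right of (4) have the same sign, so (4) has absolute value at least $e^{-CKn}$.

On the other hand, $\|\beta\|\le C$ and $\|g_v\,\phi_j\cdot(\phi_k\circ F_v)\|\le e^{CK}$ in $\mathcal B$. Expanding the exponentials, we bound the left side of (4) by
$$
n!\cdot\frac{(Cn)^n}{n!}\,e^{CKn}\,\|D^na_n(v)\|.
$$
Since $\log n=O(\log K)$, this proves (17). ∎

## 6. Proof of Theorem 1

By Proposition 3, it suffices to work in a small neighbourhood of a point $v_0$ that lies in a good open set.

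### 6.1 A uniform upper bound

*The $a_n$ extend holomorphically to a ball about $v_0$ in the complexification of $\mathcal X_{\tau/4}$, with radius independent of $n$, and $|a_n|\le C^n$ there.*

To see this, consider the equations $x_{j+1}=\Pi(v(x_j))$, $j\in\mathbb Z/m$, in $(\mathbb C^{d'})^m$ with the supremum norm. Linearize them at a periodic orbit of $F_{v_0}$. On tangent sequences the linearization is uniformly invertible, by hyperbolicity. On the normal quotient it is the shift. So its inverse is bounded independently of $m$ and of the orbit.

By the implicit function theorem, all periodic orbits continue holomorphically to a common ball, and the inverses remain uniformly bounded. For real $v$, these continuations are all the periodic orbits, by structural stability.

The determinant of the linearization is $\pm\det(I-DF_v^m)$. Its modulus is therefore at least $C^{-m}$, and its sign is constant for real $v$. There are at most $C^m$ points of period $m$. So the inner sum in (1) extends holomorphically and is bounded by $C^m$. The series (1) is then majorized by $(1-Cz)^{-1}$, which proves the claim.

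Choose $\epsilon>0$ so small that Proposition 6 holds on $B(v_0,3\epsilon)\subset\mathcal X$ and the complex ball has radius at least $4\epsilon$. On $B(v_0,3\epsilon)$, Cauchy's estimates give
$$
|D^na_n(v)[h_1,\dots,h_n]|\le(Cn)^n\prod_i\|h_i\|_{\mathcal X_{\tau/4}}. \tag{18}
$$

### 6.2 Polynomially many directions suffice

Fix a finite $\tau/4$-dense subset of $M$. Let $\mathcal T_Kh$ be the collection of jets of $h\in\mathcal X$ of order less than $K^{d+3}$ at its points. The linear map $\mathcal T_K$ has rank $r_K\le K^C$ for large $K$.

Choose $v_{K,1},\dots,v_{K,r_K}$ in the unit ball of $\mathcal X$ whose images under $\mathcal T_K$ span at least half the largest possible volume. By Cramer's rule, every unit vector can be written as
$$
h=\sum_ic_iv_{K,i}+h',\qquad|c_i|\le2,\qquad\mathcal T_Kh'=0 .
$$
The Schwarz lemma, on balls of radius $\tau$ about the chosen points, gives
$$
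\|h'\|_{\mathcal X_{\tau/4}}\le(1+2r_K)\,2^{-K^{d+3}}\le e^{-K^{d+2}}
$$
for large $K$.

Insert these decompositions into (17). Since $Kn=O(K^{d+1})$, the remainders are negligible by (18). Expanding multilinearly costs a factor of at most $(2r_K)^n$. So for every $v\in B(v_0,3\epsilon)$ and all large $K$, there are $n\in[n_K,2n_K]$ and indices $i_1,\dots,i_n$ with
$$
|D^na_n(v)[v_{K,i_1},\dots,v_{K,i_n}]|\ge e^{-CKn}. \tag{19}
$$

### 6.3 A random perturbation

Let the $t_{K,i}$ be independent and uniform on $[-1,1]$. Put
$$
\omega_K=\frac{e^{-K}}{r_K}\sum_{i=1}^{r_K}t_{K,i}\,v_{K,i},\qquad\omega=\sum_{K\ge K_1}\omega_K,
$$
where $K_1$ is so large that $\sum_{K\ge K_1}e^{-K}<\epsilon$. The law of $\omega$ has compact support in $\mathcal X$.

Fix $v\in B(v_0,2\epsilon)$ and a large $K$, and condition on all blocks other than $\omega_K$. Let $n$ be given by (19) at the point $v'=v+\omega-\omega_K$. Consider
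$$
f(t)=a_n(v'+\omega_K),\qquad t\in[-1,1]^{r_K},
$$
and let $f=\sum_jf_j$ be its expansion in homogeneous polynomials.

By §6.1, $|f_j|\le C^n(Ce^{-K})^j$ on the cube. By (19) and polarization, $\sup|f_n|\ge e^{-C_1Kn}$, where $C_1$ is an integer independent of $v'$ and $K$.

Put $C_2=2C_1+6$ and $p=\sum_{j\le C_2n}f_j$. For large $K$,
$$
\sup|f-p|\le e^{-(C_1+3)Kn},\qquad\sup|p|\ge3^{-C_2n}\sup|f_n|\ge e^{-(C_1+1)Kn}.
$$
For the second estimate we restricted $p$ to lines through the origin. A polynomial of degree $k$ bounded by $1$ on $[-1,1]$ has coefficients at most $3^k$.

By (T4), the set where $|p|\le e^{-(C_1+2)Kn}$ has probability at most $4r_Ke^{-K/C_2}$. Outside it, $|f|\ge e^{-(C_1+3)Kn}$.

These probabilities are summable in $K$. By the Borel–Cantelli lemma, the point $v+\omega$ almost surely has the following property:
$$
\text{for every large }K\text{ there is }n\in[n_K,2n_K]\text{ with }|a_n|\ge e^{-(C_1+3)Kn}. \tag{20}
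$$

The set of points of $B(v_0,\epsilon)$ where (20) fails is Borel. We have shown that $v+\omega$ lies in it with probability zero when $v\in B(v_0,2\epsilon)$. For all other $v$, the point $v+\omega$ never lies in it. So this set is shy.

### 6.4 From coefficients to resonances

Assume (20), and put $A=\sum_j|\rho_j|^{1/2}$, which is finite by (T1). Since $a_n\ne0$ for arbitrarily large $n$, there are infinitely many resonances. The product formula in (T1) gives
$$
|a_n|\le\sum_{j_1<\dots<j_n}|\rho_{j_1}\cdots\rho_{j_n}|\le A^n\,|\rho_1\cdots\rho_n|^{1/2}.
$$
For $n$ as in (20) and $m=\lceil n/2\rceil$, it follows that
$$
|\rho_1|^{m-1}|\rho_m|^{n-m+1}\ge|\rho_1\cdots\rho_n|\ge e^{-CKn}.
$$
Hence $|\rho_m|\ge e^{-C'K}$. Thus, for every large integer $K$,
$$
N_F(e^{-C'K})\ge\frac{n_K}2\ge\frac{K^d}{2\,d!}.
$$
Since $N_F$ is monotone, this is the lower bound in (3). The upper bound is (T1).

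Finally, shy sets have empty interior. So every $v\in\mathcal O$ is a limit in $\mathcal X$ of points $v_k$ satisfying (3), and $\Pi\circ v_k\to\Pi\circ v$ uniformly on $\Omega_\tau$. ∎
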